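\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\cB}{\overline{\mathbb{B}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Common nodal sets]{Common nodal sets of eigenfunctions on complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a compact complex hyperbolic manifold of complex dimension $n\geq 2$, no real hypersurface lies in the nodal sets of two linearly independent Laplace eigenfunctions. For these manifolds this answers a question of Bourgain and Rudnick. More generally, at most $c$ linearly independent eigenfunctions vanish on a CR-generic submanifold of codimension $c<n$. The same holds for cusp forms on quotients of finite volume.

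The eigenfunctions are continued to a product of two balls, and their common zero set is translated by the lattice in one factor. In the limit the two variables separate, which forces a linear relation. Using Ratner's theorem we also show that a piece of a nodal hypersurface determines the lattice up to commensurability.
\end{abstract}

\maketitle

\section{Introduction}

If a closed Riemannian manifold has an isometric involution, then all the odd Laplace eigenfunctions vanish on its fixed set. We say that a submanifold is \emph{persistent} if infinitely many linearly independent eigenfunctions vanish on it. Bourgain and Rudnick \cite{BR} asked which hypersurfaces are persistent. They proved that on the standard flat $2$-torus the persistent analytic curves are the segments of closed geodesics. On the standard tori of higher dimension they excluded analytic hypersurfaces of nowhere vanishing Gauss--Kronecker curvature.

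In negative curvature, Jung \cite{Jung} treated circles and horocycles on hyperbolic surfaces. Toth and Zelditch \cite{TZ} showed that the eigenfunctions vanishing on a hypersurface have density zero, if the hypersurface satisfies an asymmetry condition and the geodesic flow is ergodic. Their method allows an infinite exceptional sequence, and they restated the problem for submanifolds of any dimension. Results which hold for every sequence of eigenfunctions concern mass on open sets \cite{DJ,ADM}, or the full Cauchy data on a curve \cite{GZ}. They do not exclude vanishing on a hypersurface.

In this article we settle the question for complex hyperbolic manifolds, with no exceptional eigenfunctions and no geometric condition on the hypersurface.

\begin{theorem}\label{thm:hyp}
Let $M$ be a compact complex hyperbolic manifold of complex dimension $n\geq2$. If two Laplace eigenfunctions on $M$, with equal or distinct eigenvalues, vanish on a common $C^1$ real hypersurface, then they are proportional. In particular $M$ has no persistent hypersurface.
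\end{theorem}

Submanifolds are always nonempty, but they may be arbitrarily small. The proof does not use a high frequency limit, and so it also applies in higher codimension and to sums of eigenfunctions.

\subsection{Transversality along generic submanifolds}\label{subsec:notation}
Let $n\geq 2$, and let $\B$ be the unit ball of $\C^n$ with its invariant metric of holomorphic sectional curvature $-4$. Let $\Gamma$ be a lattice in $G=\PU(n,1)$. We identify functions on $M=\Gamma\backslash\B$ with $\Gamma$-invariant functions on $\B$.

Let $u_1,u_2,\dots$ be a maximal orthonormal family of nonconstant real eigenfunctions, with $-\Delta u_j=\lambda_j^2u_j$ and $\lambda_j>0$. If $M$ is not compact, we take only cusp forms. Let $\cA(\Gamma)$ be the space of functions
\begin{equation}\label{eq:A}
f=c_0+\sum_{j\geq1}c_ju_j,\qquad c_j\in\C,\qquad
\sum_{j\geq1}|c_j|e^{\kappa\lambda_j}<\infty\ \text{ for some }\kappa>\pi/4.
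\end{equation}

As in CR geometry, a $C^1$ real submanifold $S\subset\B$ is called \emph{generic} if $T_xS+iT_xS=\C^n$ for all $x\in S$. Every real hypersurface is generic. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $S\subset\B$ be a generic submanifold of real codimension $c<n$. Let $f_1,\dots,f_k\in\cA(\Gamma)$ be linearly independent and vanish on $S$. Then $df_1,\dots,df_k$ are linearly independent over $\C$ at every point of a dense open subset of $S$. In particular $k\leq c$.
\end{theorem}

One step in its proof is a statement about functional independence.

\begin{theorem}\label{thm:rank}
Let $f_1,\dots,f_k\in\cA(\Gamma)$ be linearly independent modulo constants. Then the matrix $(\partial f_l/\partial z_m)$ has rank $\min(k,n)$ on a dense open subset of $\B$.
\end{theorem}

\subsection{Some applications}

\begin{corollary}\label{cor:persistent}
Let $M$ be a compact complex hyperbolic manifold of complex dimension $n\geq2$. Every tangent space of a persistent submanifold of real dimension greater than $n$ lies in a complex hyperplane. If $n\geq3$, a persistent submanifold of real codimension two is a complex hypersurface.
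\end{corollary}

\begin{corollary}\label{cor:critical}
The critical set of a nonconstant $f\in\cA(\Gamma)$ contains no generic submanifold of codimension less than $n$.
\end{corollary}

\begin{corollary}\label{cor:heat}
Let $M$ be compact, let $v_1,v_2$ be distributions on $M$, and let $t>0$. If $e^{t\Delta}v_1$ and $e^{t\Delta}v_2$ vanish on a common real hypersurface, then $v_1$ and $v_2$ are linearly dependent.
\end{corollary}

\subsection{Necessity of the hypotheses}\label{subsec:sharp}
Consider the Hermitian form $|x_1|^2+\dots+|x_n|^2-\sqrt2|x_0|^2$ over $\mathbb{Q}(\sqrt2,i)$. A principal congruence subgroup of its unitary group, of large rational level, gives a torsion free cocompact lattice in $G$. This lattice is normalized by $z\mapsto\bar z$ and by $z\mapsto(z_1,\dots,z_{n-1},-z_n)$. Hence $\B\cap\R^n$ and $\B\cap\{z_n=0\}$ are persistent. The first is generic of codimension $n$. The second has codimension two and is not generic. So neither condition on $S$ can be dropped from Theorem~\ref{thm:main}.

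The bound $k\leq c$ is attained. By Theorem~\ref{thm:rank} there is a point $x$ at which $\partial u_1,\dots,\partial u_c$ are independent. Near $x$, the functions $u_l-u_l(x)$ cut out a generic submanifold of codimension $c$.

The constant $\pi/4$ in \eqref{eq:A} cannot be lowered. For compact $M$ the coefficients of $u_1^2$ are $O(e^{-\kappa\lambda_j})$ for every $\kappa<\pi/4$; see \cite{KS} or \S\ref{subsec:square}. The functions $u_1$ and $u_1^2$ have the same zeros.

\subsection{Complex subvarieties and pairs of lattices}
We do not classify the persistent submanifolds which are nowhere generic or have dimension at most $n$. We can exclude the complex ones with large fundamental group.

\begin{theorem}\label{thm:complex}
Suppose that $\Gamma$ is torsion free. Let $C$ be a connected complex manifold, and let $\varphi:C\to M$ be a holomorphic map such that $\varphi_*\pi_1(C)$ contains an infinite normal subgroup of $\Gamma$. If $f\in\cA(\Gamma)$ is constant on $\varphi(C)$, then $f$ is constant.
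\end{theorem}

By the Lefschetz theorem this applies to a smooth curve obtained from a compact $M$ by successive hyperplane sections.

Theorem~\ref{thm:hyp} also holds for eigenfunctions of different manifolds.

\begin{theorem}\label{thm:two}
Let $\Gamma_1,\Gamma_2$ be lattices in $G$, and let $f_1\in\cA(\Gamma_1)$ and $f_2\in\cA(\Gamma_2)$ be nonzero. If they vanish on a common $C^1$ real hypersurface of $\B$, then they are proportional and the two lattices are commensurable.
\end{theorem}

Several of our tools come from earlier work. Complexifying the nodal hypersurface is also the first step in \cite{BR}. The holomorphic continuation of automorphic functions which we use was developed by Sarnak \cite{Sarnak}, Bernstein and Reznikov \cite{BeRe}, and Kr\"otz and Stanton \cite{KS}. Translating an analytic set by lattice elements near a boundary point of the ball is a device familiar from the work of Mok \cite{Mok}. The observation which drives the proofs is that the derivative of a continued eigenfunction in one variable is continuous up to the boundary in the other variable.

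\section{Deduction of Theorem~\ref{thm:hyp} and the corollaries from Theorem~\ref{thm:main}}

Theorem~\ref{thm:hyp} is the case $c=1$ of Theorem~\ref{thm:main}, applied to a local lift of the hypersurface.

\begin{proof}[Proof of Corollary~\ref{cor:persistent}]
If $T_xS+iT_xS=\C^n$ at one point, then $S$ is generic near that point. By Theorem~\ref{thm:main} it is then not persistent. In codimension two, a tangent space contained in a complex hyperplane equals that hyperplane. A $C^1$ submanifold with complex tangent spaces is locally the graph of a solution of the Cauchy--Riemann equations, so it is complex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:critical}]
Suppose that $df=0$ at every point of a connected submanifold $S$ of this kind. Then $f$ takes a constant value $a$ on $S$. This contradicts Theorem~\ref{thm:main} for the single function $f-a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
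The coefficients of a distribution grow at most polynomially in $\lambda_j$. By Weyl's law $e^{t\Delta}v_l\in\cA(\Gamma)$. Now apply Theorem~\ref{thm:main} with $c=1$, and use the injectivity of $e^{t\Delta}$.
\end{proof}

We turn to the proof of Theorem~\ref{thm:main}. For standard facts on complex analytic sets we refer to \cite{Chirka}.

\section{Boundary behaviour of polarized eigenfunctions}

Let $\Xi=\B\times\B$, with holomorphic coordinates $(z,\bar w)$. Thus a holomorphic function $f(z,w)$ on $\Xi$ is holomorphic in $z$ and antiholomorphic in $w$. We write $df=\partial f+\db f$, where $\partial$ is the differential in $z$ and $\db$ is the differential in $\bar w$.

A holomorphic function on $\Xi$ which vanishes on an open subset of the diagonal is zero. So a function $f$ on $\B$ has at most one \emph{polarization}, that is, a holomorphic function on $\Xi$ with $f(z,z)=f(z)$. The polarization of $f\circ g$, for $g\in G$, is $f(gz,gw)$.

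Let $\cB$ be the closed ball. We call a bounded function $f$ on $\B$ \emph{tame} if it has a polarization such that
\begin{enumerate}
\item[(i)] $\partial f$ extends continuously to $\B\times\cB$, and
\item[(ii)] $\db f$ extends continuously to $\cB\times\B$.
\end{enumerate}

\begin{proposition}\label{prop:tame}
Every $f\in\cA(\Gamma)$ is tame.
\end{proposition}

In the later sections this is the only property of $\cA(\Gamma)$ that we use, besides $\Gamma$-invariance.

\subsection{The boundary distribution}
For $z,w\in\B$, $b\in\partial\B$ and $s\in\C$, put
\[
P(z,b)=\frac{1-|z|^2}{|1-\langle z,b\rangle|^2},\qquad
P_s(z,w,b)=\frac{(1-\langle z,w\rangle)^s}{(1-\langle z,b\rangle)^s(1-\langle b,w\rangle)^s},
\]
where $\langle z,w\rangle=\sum z_l\bar w_l$ and all powers are principal. Then $P_s(\cdot,\cdot,b)$ is the polarization of $P(\cdot,b)^s$, and $-\Delta P^s=4s(n-s)P^s$. The formula
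\[
\pi_s(g)\psi(b)=P(g0,b)^s\psi(g^{-1}b)
\]
defines a representation of $G$ on $C^\infty(\partial\B)$, and $\pi_s(g)P(z,\cdot)^s=P(gz,\cdot)^s$.

Fix $u=u_j$ and $\lambda=\lambda_j$. Define $s$ by $4s(n-s)=\lambda^2$, $\re s\geq n/2$ and $\im s\geq0$. Then
\begin{equation}\label{eq:s}
1\leq\re s<n,\qquad \im s\leq\lambda/2.
\end{equation}
If $\lambda\geq n$, then $\re s=n/2$. For the finitely many other $j$, the number $s$ is real. In this section constants do not depend on $j$. The following lemma is standard; cf.\ \cite[\S\S3--4]{BeRe}.

\begin{lemma}\label{lem:T}
There are constants $C,N$, and for each $u$ a distribution $T$ on $\partial\B$, such that $u(z)=T(P(z,\cdot)^s)$ and the distributions $T_g=T\circ\pi_s(g)$ satisfy
\begin{equation}\label{eq:T}
|T_g(\psi)|\leq C(1+\lambda)^N\|\psi\|_{C^N}\qquad\text{for all } g\in G.
\end{equation}
\end{lemma}

\begin{proof}
The representation $\pi_s$ preserves an inner product which is continuous on $C^\infty(\partial\B)$. For $\re s=n/2$ it is that of $L^2(\partial\B)$. For $n/2<s<n$ it is that of the complementary series \cite{Kostant,JW}.

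Regard $u$ as a vector in $L^2(\Gamma\backslash G)$. By the mean value property, $u$ and the vector $1$ of $\pi_s$ have the same normalized matrix coefficient, namely the spherical function of eigenvalue $\lambda^2$. With suitable normalizations, $1\mapsto u$ therefore extends to a $G$-equivariant isometry $\iota$ between the closed $G$-spans of these vectors. Extend $\iota$ by zero on the orthogonal complement. It maps $C^\infty(\partial\B)$ to smooth vectors. Put $T(\psi)=(\iota\psi)(e)$. Then $T_g(\psi)=(\iota\psi)(g)$, and $u(g0)=T_g(1)=T(P(g0,\cdot)^s)$.

The supremum of $|\iota\psi|$ is bounded by a constant times an $L^2$ Sobolev norm of fixed order. For compact $M$ this is Sobolev's inequality. At depth $t$ in a cusp, that inequality loses a factor $e^{O(t)}$. However, the closed orbits of the corresponding unipotent radical have diameter $O(e^{-t})$, and $\iota\psi$ and its derivatives have mean zero on them. So each further derivative gains a factor $O(e^{-t})$, and the bound holds again.

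Finally, the Lie algebra acts in $\pi_s$ by first order operators whose coefficients are affine in $s$. This gives \eqref{eq:T}.
\end{proof}

\subsection{Dyadic decomposition}
By Lemma~\ref{lem:T}, $u\circ g$ has the polarization $T_g(P_s(z,w,\cdot))$. Let $e_1=(1,0,\dots,0)$. For $0\leq r<1$, differentiation gives
\[
\Phi(g,r):=\partial(u\circ g)(0,re_1)=s\,T_g(\psi_r),\qquad
\psi_r(b)=(\bar b-re_1)(1-rb_1)^{-s}.
\]
We estimate this by the dyadic method of Bernstein and Reznikov \cite[\S5]{BeRe}. They obtain a logarithmic bound for the continued function itself. For the derivative, the factor $\bar b-re_1$ makes the sum converge.

\begin{lemma}\label{lem:Phi}
The function $\Phi$ extends continuously to $G\times[0,1]$, and
\[
|\Phi|\leq C(1+\lambda)^{2N+1}e^{\pi\lambda/4}.
\]
\end{lemma}

\begin{proof}
Let $a_t\in G$ be the one-parameter group
\[
a_t(z_1,z')=\Bigl(\frac{z_1+\tau}{1+\tau z_1},\ \frac{\sqrt{1-\tau^2}\,z'}{1+\tau z_1}\Bigr),\qquad\tau=\tanh t.
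\]
Choose $\theta\in C^\infty(\partial\B)$ equal to $1$ near $e_1$ and to $0$ near $-e_1$. Then $\chi=\theta-\theta\circ a_{-1}$ vanishes near $\pm e_1$, and
\[
1=(1-\theta)+\sum_{m=0}^{L-1}\chi\circ a_{-m}+\theta\circ a_{-L}.
\]
Therefore
\begin{equation}\label{eq:dyadic}
\begin{split}
T_g(\psi_r)=T_g\bigl((1-\theta)\psi_r\bigr)
&+\sum_{m=0}^{L-1}T_{ga_m}\bigl(\chi\cdot\pi_s(a_{-m})\psi_r\bigr)\\
&+T_{ga_L}\bigl(\theta\cdot\pi_s(a_{-L})\psi_r\bigr).
\end{split}
\end{equation}
Fix $r<1$ and $s$. On the support of $\theta$, the functions $\psi_r\circ a_L$ are bounded in $C^N$, and $P(a_{-L}0,\cdot)^s\to0$ in $C^N$. So by \eqref{eq:T} the last term tends to zero as $L\to\infty$.

For the $m$-th term put $\tau=\tanh m$ and
\[
\mu=\frac{1-\tau^2}{1-r\tau},\qquad
\sigma=\frac{r-\tau}{1-r\tau}\in[-1,1],\qquad
q(b)=(1+\tau\bar b_1)(1-\sigma b_1).
\]
A direct computation gives $1-r(a_mb)_1=\mu^{-1}P(a_{-m}0,b)\,q(b)$. Hence $\re q\geq0$, and
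\begin{equation}\label{eq:piece}
\pi_s(a_{-m})\psi_r(b)=\mu^s\,q(b)^{-s}\,\bigl(\overline{a_mb}-re_1\bigr).
\end{equation}

On the support of $\chi$, the function $|q|$ is bounded above and below, uniformly in $m\geq0$ and $r\in[0,1]$. Since $|\arg q|\leq\pi/2$, \eqref{eq:s} gives the following bounds on this support:
\[
\|q^{-s}\|_{C^N}\leq C(1+\lambda)^Ne^{\pi\lambda/4},\qquad
\|\overline{a_mb}-re_1\|_{C^N}\leq C(e^{-m}+1-r).
\]
Also $\mu\leq2$ and $\mu(1-r)\leq1-\tau^2\leq4e^{-2m}$, while $|\mu^s|\leq2^n\mu$ by \eqref{eq:s}. Thus the product of $\chi$ and \eqref{eq:piece} has $C^N$ norm at most
\[
C(1+\lambda)^Ne^{\pi\lambda/4}e^{-m},
\]
and it depends continuously on $r\in[0,1]$. The same holds for $(1-\theta)\psi_r$, with $m=0$. By \eqref{eq:T} and \eqref{eq:dyadic}, $\Phi$ is the sum of a series of continuous functions on $G\times[0,1]$ which converges uniformly and satisfies the stated bound.
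\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
For $r<1$ we have
\[
\partial u(g0,g(re_1))=\Phi(g,r)\circ(dg_0)^{-1}.
\]
The map $(g,r)\mapsto(g0,g(re_1))$ from $G\times[0,1]$ onto $\B\times\cB$ is continuous and proper, so it is a quotient map. The right side is constant on its fibres. This is clear for $r<1$. For $r=1$ it follows by taking limits, because $g0$ and $ge_1$ determine $g(re_1)$ for every $r$.

Hence $\partial u$ extends continuously to $\B\times\cB$, and on compact subsets it is $O((1+\lambda)^{2N+1}e^{\pi\lambda/4})$. Since $u(z,w)=\overline{u(w,z)}$, the same holds for $\db u$ on $\cB\times\B$.

For $f$ as in \eqref{eq:A}, the series $\sum c_j\partial u_j$ and $\sum c_j\db u_j$ thus converge locally uniformly on these two sets. By \eqref{eq:T} the series $\sum c_ju_j$ converges uniformly on the diagonal, to a bounded function. It therefore converges locally uniformly on $\Xi$, and $f$ is tame.
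\end{proof}

\subsection{The square of an eigenfunction}\label{subsec:square}
We verify the decay quoted in \S\ref{subsec:sharp}, following \cite[\S0.4]{BeRe}. Let $M$ be compact and $c_j=\langle u_1^2,u_j\rangle$. Project the function $g\mapsto u_1(gz,gw)^2$ orthogonally to the closed $G$-span of $u_j$. The result is $c_j\iota(P_s(z,w,\cdot))$, since this is true for $z=w$ and both sides are holomorphic on $\Xi$. Taking $(z,w)=(0,re_1)$, we get
\[
|c_j|\,\|(1-rb_1)^{-s}\|_{L^2(\partial\B)}\leq C_r\qquad(\lambda_j\geq n).
\]
Given $\kappa<\pi/4$, choose $r$ with $\arcsin r>2\kappa$. Then $\arg(1-rb_1)>2\kappa$ on a nonempty open set. As $\im s\geq(\lambda_j-n)/2$, it follows that $c_j=O(e^{-\kappa\lambda_j})$.

\section{Nondivergence and limits of translates}

Let $F=(f_1,\dots,f_k)$ consist of tame $\Gamma$-invariant functions. We regard $\partial F$ and $\db F$ as $k\times n$ matrices.

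A bounded harmonic function on a complete space of finite volume such as $M$ is constant. In particular:
\begin{equation}\label{eq:const}
\text{a tame $\Gamma$-invariant function $f$ with $\partial\db f=0$ is constant.}
\end{equation}

\begin{lemma}\label{lem:min}
Let $\omega$ be a linear combination, with constant coefficients, of wedge products of the $\partial f_l$. Suppose that for some $\eta\in\partial\B$ the form $\omega(\cdot,\eta)$ vanishes on a nonempty open subset of $\B$. Then $\omega=0$ on $\Xi$.
\end{lemma}

\begin{proof}
The form $\omega(\cdot,\eta)$ is a locally uniform limit of holomorphic forms, so it vanishes on all of $\B$. By invariance $\omega(\cdot,\gamma\eta)=0$ for every $\gamma\in\Gamma$. Every $\Gamma$-orbit in $\partial\B$ is dense, so $\omega=0$ on $\B\times\partial\B$. Now apply the maximum principle in $w$.
\end{proof}

The next lemma provides translates of an analytic set which stay out of the cusps.

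\begin{lemma}\label{lem:nondiv}
Let $Z\subset\B$ be a closed complex analytic set without isolated points. Let $J$ be continuous on $\cB$, holomorphic on $\B$, and not identically zero on $Z$. Then there are $z_i\in Z$ and $\gamma_i\in\Gamma$ such that
\[
z_i\to\xi\in\partial\B,\qquad J(\xi)\neq0,\qquad p_i:=\gamma_i^{-1}z_i\to p\in\B.
\]
Moreover $\gamma_i0\to\xi$, and we may assume that $\gamma_i^{-1}0\to\eta\in\partial\B$.
\end{lemma}

\begin{proof}
There is a locally finite $\Gamma$-invariant family of disjoint open horoballs whose complement $\B_0$ is compact modulo $\Gamma$. The family is empty if $M$ is compact. Choose $z_0\in Z$ with $|J(z_0)|=2\epsilon>0$. It is enough to show that
\[
K=\{z\in Z\cap\B_0:|J(z)|\geq\epsilon\}
\]
is not compact.

Suppose that it is. Let $Z'$ be the connected component of $z_0$ in $\{z\in Z:|J(z)|>\epsilon\}$. A horoball of the family which meets $Z'$ either contains $Z'$ or has a point of $K$ on its boundary. So there are only finitely many such horoballs. Their centres $\xi_1,\dots,\xi_m$ are the only possible accumulation points of $Z'$ on $\partial\B$.

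Put $h(z)=\prod_{l=1}^m(1-\langle z,\xi_l\rangle)$. At every point of $\overline{Z'}\smallsetminus Z'$ we have $|J|=\epsilon$ or $h=0$. The maximum principle on $Z'$, applied to $J^Lh$, gives
\[
(2\epsilon)^L|h(z_0)|\leq2^m\epsilon^L\qquad\text{for all }L\geq1.
\]
This is impossible, since $h(z_0)\neq0$.
\end{proof}

\begin{lemma}[Separation Lemma]\label{lem:split}
Let $\gamma_i\in\Gamma$ satisfy $\gamma_i0\to\xi\in\partial\B$ and $\gamma_i^{-1}0\to\eta\in\partial\B$. Put $F_i(z,w)=F(\gamma_iz,w)$. Then, locally uniformly on $\Xi$,
\begin{equation}\label{eq:split}
\partial F_i(z,w)\to\partial F(z,\eta),\qquad \db F_i(z,w)\to\db F(\xi,w).
\end{equation}
Suppose also that $F_i(p_i,w_0)=0$, where $p_i\to p\in\B$. Then $F_i(z,w)$ converges locally uniformly to a map $\alpha(z)+\beta(w)$ with $\alpha(p)=\beta(w_0)=0$ and $\partial\alpha=\partial F(\cdot,\eta)$.
\end{lemma}

\begin{proof}
We have $\gamma_iz\to\xi$ and $\gamma_i^{-1}w\to\eta$, locally uniformly on $\B$. The second limit in \eqref{eq:split} follows from tameness. So does the first, because $F_i(z,w)=F(z,\gamma_i^{-1}w)$. The last assertion follows by integration.
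\end{proof}

\section{Independence of the differentials}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\rho$ be the maximal rank of $\partial F$ on $\Xi$. A nonzero minor cannot vanish on an open subset of the diagonal. So it is enough to prove that $\rho=\min(k,n)$.

Suppose that $\rho<\min(k,n)$. By \eqref{eq:const}, $\rho\geq1$. After reordering the functions and discarding some of them, we may assume that $k=\rho+1$, and that for $F'=(f_1,\dots,f_\rho)$ the matrix $\partial F'$ has rank $\rho$ at a point $(z_0,w_0)$. A prime on a map to $\C^k$ will denote its first $\rho$ components. Subtracting constants, we assume that $F(z_0,w_0)=0$.

\smallskip
\emph{Step 1. There is an antiholomorphic map $\beta:\B\to\C^k$ such that the differential of $F(z,w)-\beta(w)$ has rank at most $\rho$ on $\Xi$.}

Near $(z_0,w_0)$ the map $(z,w)\mapsto(F'(z,w),w)$ is a submersion, and $f_k$ is constant on its fibres. Hence
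\begin{equation}\label{eq:Psi}
f_k(z,w)=\Psi(F'(z,w),w)
\end{equation}
near this point. Here $\Psi(y,w)$ is holomorphic in $(y,\bar w)$ for $|y|<2\delta$ and for $w$ in a ball $W$ about $w_0$. By analytic continuation \eqref{eq:Psi} holds on the connected component $\Omega$ of $(z_0,w_0)$ in
\[
\{(z,w)\in\B\times W:|F'(z,w)|<2\delta\}.
\]

Let $Z$ be the connected component of $z_0$ in $\{z:F'(z,w_0)=0\}$. It has no isolated points, because $\rho<n$. Since $Z\times\{w_0\}\subset\Omega$, the whole of $F$ vanishes on $Z\times\{w_0\}$. Apply Lemma~\ref{lem:nondiv} with $J=1$, and then Lemma~\ref{lem:split}. We obtain $F_i\to\alpha+\beta$.

Choose small balls $U$ about $p$ and $W_0\subset W$ about $w_0$ on which $|\alpha'|<\delta/2$ and $|\beta'|<\delta/2$. For large $i$ the connected set $\gamma_iU\times W_0$ contains $(z_i,w_0)$, and $|F'|<2\delta$ on it. So it lies in $\Omega$. Passing to the limit in \eqref{eq:Psi}, we get
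\[
\alpha_k(z)+\beta_k(w)=\Psi(\alpha'(z)+\beta'(w),w)\qquad\text{on }U\times W_0.
\]
Comparing this with the case $w=w_0$ gives
\begin{equation}\label{eq:Psi2}
\Psi(y+\beta'(w),w)=\Psi(y,w_0)+\beta_k(w)
\end{equation}
for $y\in\alpha'(U)$ and $w\in W_0$.

By Lemma~\ref{lem:min}, applied to $\partial f_1\wedge\dots\wedge\partial f_\rho$, the map $\alpha'$ has rank $\rho$ somewhere in $U$. Thus $\alpha'(U)$ has nonempty interior, and \eqref{eq:Psi2} holds for all $|y|<\delta$. Substituting $y=F'(z,w)-\beta'(w)$ and using \eqref{eq:Psi}, we obtain
\[
f_k-\beta_k=\Psi(F'-\beta',w_0)
\]
near $(z_0,w_0)$. So $d(F-\beta)$ has rank at most $\rho$ on an open set, and hence on $\Xi$.

\smallskip
\emph{Step 2. A linear relation.}

Let $\xi_1\in\partial\B$ be arbitrary. Choose $\gamma_i\in\Gamma$ with $\gamma_i0\to\xi_1$ and $\gamma_i^{-1}0\to\eta_1\in\partial\B$. The maps $F(\gamma_iz,w)-\beta(w)$ have rank at most $\rho$. By \eqref{eq:split}, so does the $k\times2n$ matrix
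\[
\bigl[\ \partial F(z,\eta_1)\ \big|\ \db F(\xi_1,w)-\db\beta(w)\ \bigr],
\]
for all $z$ and $w$. Fix $w$, and let $v\in\C^k$ be a column of the second block. It does not depend on $z$. The rank condition says that
\[
\omega=\sum_{l=1}^k(-1)^lv_l\,\partial f_1\wedge\dots\wedge\widehat{\partial f_l}\wedge\dots\wedge\partial f_k
\]
vanishes on $\B\times\{\eta_1\}$. By Lemma~\ref{lem:min} it vanishes at $(z_0,w_0)$. This means that $v$ lies in the image of $\partial F(z_0,w_0)$, which is a fixed hyperplane of $\C^k$.

Let $\ell$ be a linear form with this hyperplane as kernel, and put $f=\ell\circ F$. We have shown that
\[
\db f(\xi_1,w)=\db(\ell\circ\beta)(w)\qquad\text{for all }\xi_1\in\partial\B,\ w\in\B.
\]
By the maximum principle $\db f(z,w)$ does not depend on $z$. By \eqref{eq:const} the function $f$ is constant. This contradicts the independence of the $f_l$ modulo constants.
\end{proof}

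\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Lift $\varphi$ to a map $\tilde\varphi:\tilde C\to\B$ of the universal cover, and let $Z$ be its image. Then $Z$ is invariant under an infinite normal subgroup of $\Gamma$. The limit set of this subgroup is nonempty, closed and $\Gamma$-invariant, so it is $\partial\B$. Hence $\partial\B\subset\overline Z$.

The function $f(\tilde\varphi(x),\tilde\varphi(y))$ is holomorphic in $x$, antiholomorphic in $y$, and constant for $x=y$. So $f$ is constant on $Z\times Z$. Let $z_1,z_2\in Z$. Integrating $\partial f$, we see that $f(z_1,\cdot)-f(z_2,\cdot)$ extends continuously to $\cB$. It vanishes on $Z$, hence on $\partial\B$, and hence on $\B$.

Therefore, for each $w$, the function $\db f(\cdot,w)$ is constant on $Z$. By the same reasoning it is constant on $\B$. Now apply \eqref{eq:const}.
\end{proof}

\section{Translates of the complexified zero set}

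In this section we prove Theorem~\ref{thm:main}. Since the $f_l$ vanish on $S$, they are linearly independent modulo constants. Their differentials along $S$ lie in the complexified conormal space, which has dimension $c$. So the inequality $k\leq c$ follows from the first assertion of the theorem.

Suppose that the first assertion fails. Then, after shrinking $S$,
\begin{equation}\label{eq:rho}
F=0\quad\text{and}\quad\rank dF\leq\rho:=\min(c,k-1)\quad\text{on }S.
\end{equation}
We will show that $\rank\partial F\leq\rho$ on $\Xi$. As $\rho<\min(k,n)$, this contradicts Theorem~\ref{thm:rank}.

\subsection{Complexification}\label{subsec:complexify}
The conditions in \eqref{eq:rho} define a real analytic subset of $\B$. Such a set is a countable union of real analytic submanifolds \cite{Loj}. By Baire's theorem one of them contains a nonempty open subset of $S$. Near a point of that subset it is generic and has codimension at most $c$. So we may assume that $S$ is real analytic, of codimension at most $c$.

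Let $\phi$ be a local analytic parametrization of $S$, extended holomorphically to a small complex ball. Then
\[
S_\C=\{(\phi(t),\phi(\bar t))\}
\]
is a connected complex submanifold of $\Xi$, of complex codimension at most $c$. By the identity theorem \eqref{eq:rho} holds on $S_\C$. At a real parameter the image of $d\phi$ is $T_xS+iT_xS=\C^n$. After shrinking, the projection $(z,w)\mapsto z$ is therefore a submersion on $S_\C$.

\subsection{Equations of full rank}
The functions $f_l$ may vanish to high order on $S_\C$. We obtain better equations by adjoining Jacobian minors, as in Boardman's construction \cite{Boardman}.

Let $\cR$ be the ring of holomorphic functions on $\Xi$ which extend continuously to $\cB\times\B$. By Cauchy's formula it is stable under the operators $\db_l=\partial/\partial\bar w_l$. Put
\[
\cI=\{f_1,\dots,f_k\}\cup\{h\in\cR:h=0\text{ on }S_\C\}.
\]
By tameness $\db_lh\in\cR$ for every $h\in\cI$. By \eqref{eq:rho}, $\cI$ contains all minors of $\db F$ of order $\rho+1$.

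\begin{lemma}\label{lem:Y}
There are an irreducible closed analytic set $Y\subset\Xi$ of codimension $r\leq c$, and functions $h_1,\dots,h_r\in\cI$, with the following properties.
\begin{enumerate}
\item[(a)] Every element of $\cI$ vanishes on $Y$.
\item[(b)] After renumbering the coordinates of $w$, the function
\[
J=\det(\db_lh_m)_{1\leq l,m\leq r}\in\cR
\]
is nonzero at some point $(z_0,w_0)\in Y$.
\item[(c)] $\rank\partial F\leq\rho$ on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the largest dimension, at a point of $S_\C$, of the span of $\{\db h:h\in\cI\}$. The differentials $dh$ are conormal to $S_\C$, so $r\leq c$. Choose $H=(h_1,\dots,h_r)$, a numbering of the coordinates, and $(z_0,w_0)\in S_\C$ so that $J(z_0,w_0)\neq0$. (If $r=0$ we read $J=1$. Then (a) will give $F=0$, so this case does not occur.)

In a small polydisc about $(z_0,w_0)$, the set $\{H=0\}$ is a connected graph over the variables $z,w_{r+1},\dots,w_n$. Let $Y$ be the irreducible component of $\{H=0\}$ which contains this graph. Let $V_z$ be the fibre of the graph over $z$. It is connected, and for $z$ near $z_0$ it meets $S_\C$.

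For $l>r$, let $D_lh$ be the Jacobian determinant of $(h_1,\dots,h_r,h)$ with respect to $(\bar w_1,\dots,\bar w_r,\bar w_l)$. If $h\in\cI$, then $D_lh\in\cR$, and $D_lh$ vanishes on $S_\C$ by the maximality of $r$. Thus $D_l\cI\subset\cI$.

The vector field $D_l$ annihilates $H$, and it equals $J\db_l$ plus a combination of $\db_1,\dots,\db_r$. So $D_{r+1},\dots,D_n$ form a frame tangent to each $V_z$. It follows that for $h\in\cI$ the restriction $h|_{V_z}$ vanishes to infinite order at every point of $V_z\cap S_\C$. Hence $h=0$ on $V_z$ for all $z$ near $z_0$. Since $Y$ is irreducible, (a) follows.

Near $(z_0,w_0)$, the set $Y$ projects submersively to the variable $z$, and $F=0$ on $Y$. So at these points the image of $\partial F$ lies in the image of $\db F$. By (a) the latter has dimension at most $\rho$. Irreducibility gives (c).
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
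Let $Z=\{z:(z,w_0)\in Y\}$. It is cut out of $Y$ by $n$ equations, so each of its components has dimension at least $n-r\geq1$. Apply Lemma~\ref{lem:nondiv} to $Z$ and $J(\cdot,w_0)$. Put
\[
Y_i=\{(z,w):(\gamma_iz,w)\in Y\},\qquad H_i(z,w)=H(\gamma_iz,w).
\]
Then $(p_i,w_0)\in Y_i\subset\{H_i=0\}$.

The maps $H_i$ converge locally uniformly on $\Xi$ to a holomorphic map $H_\infty$. Indeed, a component $h\in\cR$ gives the limit $h(\xi,w)$, and for a component $f_l$ we use Lemma~\ref{lem:split}. We have $H_\infty(p,w_0)=0$. At this point the Jacobian of $H_\infty$ with respect to $\bar w_1,\dots,\bar w_r$ is $J(\xi,w_0)\neq0$.

By the implicit function theorem there is a relatively compact polydisc $U\times W$ about $(p,w_0)$ with the following property. For all large $i$, the zero set of $H_i$ in $U\times W$ is a connected graph over the full range of the variables $z,w_{r+1},\dots,w_n$. The set $Y_i\cap(U\times W)$ is a nonempty closed analytic subset of this graph, of the same dimension. So it is the whole graph.

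Thus for every $z\in U$ and all large $i$ there is $w_i\in W$ with $(z,w_i)\in Y_i$. By Lemma~\ref{lem:Y}(c), $\rank\partial F_i(z,w_i)\leq\rho$. By \eqref{eq:split},
\[
\rank\partial F(z,\eta)\leq\rho\qquad\text{for all }z\in U.
\]
Apply Lemma~\ref{lem:min} to each wedge product of $\rho+1$ of the $\partial f_l$. We get $\rank\partial F\leq\rho$ on $\Xi$, which is the required contradiction.
\end{proof}

\section{Ratner's theorem and pairs of lattices}

We use the following consequence of Ratner's theorem \cite{Ratner} and of Shah's theorem on expanding translates of horospheres \cite{Shah}.

\begin{theorem}[Ratner, Shah]\label{thm:RS}
Let $\Gamma_1,\Gamma_2$ be incommensurable lattices in $G$, and let $G_\xi$ be the stabilizer of a point $\xi\in\partial\B$. Then
\[
\{(\gamma_1g,\gamma_2g):\gamma_1\in\Gamma_1,\ \gamma_2\in\Gamma_2,\ g\in G_\xi\}
\]
is dense in $G\times G$.
\end{theorem}

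\begin{proof}
Consider the orbit of the identity coset in $(\Gamma_1\times\Gamma_2)\backslash(G\times G)$ under the diagonal copy of $G$. By \cite{Ratner} its closure is an orbit of finite volume of a closed subgroup containing the diagonal. Since $G$ is simple with trivial centre, that subgroup is the diagonal or $G\times G$. In the first case $\Gamma_1\cap\Gamma_2$ would be a lattice. So the orbit is dense.

By \cite{Shah}, suppose that a noncompact simple Lie subgroup of a Lie group has a dense orbit on a quotient by a lattice. Then the orbit of the same point under the group generated by a nontrivial $\R$-diagonalizable element and its expanding horospherical subgroup is also dense. The group $G_\xi$ contains a group of this form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Both functions are tame and nonconstant. By \eqref{eq:const}, neither $\partial f_l$ nor $\db f_l$ vanishes identically. If the lattices are commensurable, we apply Theorem~\ref{thm:main} to the lattice $\Gamma_1\cap\Gamma_2$. This is allowed because its proof used only tameness and invariance. Suppose then that they are incommensurable.

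As in \S\ref{subsec:complexify}, we may assume that the common hypersurface $S$ is analytic. Let $Y$ be an irreducible component of $\{f_1=f_2=0\}\subset\Xi$ containing $S_\C$. It has codimension one, so $df_1\wedge df_2=0$ at every point of $Y$. In particular
\begin{equation}\label{eq:wedge}
\db f_1\wedge\db f_2=0\quad\text{at every point of }Y.
\end{equation}

Fix $(z_0,w_0)\in Y$. The set $Z=\{z:(z,w_0)\in Y\}$ has no isolated points, because $n\geq2$. Apply Lemma~\ref{lem:nondiv} with $\Gamma=\Gamma_1$ and $J=1$, and define $Y_i$ as before. By Lemma~\ref{lem:split},
\[
f_1(\gamma_iz,w)\to\alpha(z)+\beta(w),\qquad\alpha(p)=\beta(w_0)=0.
\]
By Lemma~\ref{lem:min}, $\alpha$ is not constant. Choose a small disc $D$ centred at $p$ in a complex line, such that $\alpha$ has no zero on $\partial D$. Put $D_i=D+(p_i-p)$. There is a ball $W$ about $w_0$ such that, for all large $i$, the function $f_1(\gamma_iz,w)$ has no zero on $\partial D_i\times W$.

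The analytic set $Y_i\cap(D_i\times W)$ contains $(p_i,w_0)$ and has dimension at least $n$. Its projection to $W$ is proper and has finite fibres, so it is onto. Thus for each $w\in W$ there are $x_i\in D_i$ with $(\gamma_ix_i,w)\in Y$. Since $\gamma_ix_i\to\xi$, \eqref{eq:wedge} and tameness give
\[
(\db f_1\wedge\db f_2)(\xi,w)=0
\]
for all $w\in W$, and hence for all $w\in\B$.

For $(g_1,g_2)\in G\times G$ put
\[
\omega_{g_1,g_2}=\db(f_1\circ g_1)\wedge\db(f_2\circ g_2).
\]
Let $X$ be the set of pairs for which $\omega_{g_1,g_2}(\xi,\cdot)=0$. We have just shown that $X$ contains the identity. It is closed, by tameness. It is invariant under $\Gamma_1\times\Gamma_2$ on the left, and under the diagonal copy of $G_\xi$ on the right. By Theorem~\ref{thm:RS}, $X=G\times G$.

Applying this to the pairs $(g_1g,g_2g)$ with $g\in G$, we see that every $\omega_{g_1,g_2}$ vanishes on $\partial\B\times\B$. By the maximum principle it vanishes at $(0,0)$. But we can choose $g_1$ and $g_2$ so that both covectors $\db(f_l\circ g_l)(0,0)$ are nonzero. Since $n\geq2$, composing $g_2$ with a unitary rotation makes them linearly independent. This contradiction completes the proof.
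\end{proof}

\end{document}
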